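\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\mathbf p}
\newcommand{\bs}{\mathbf s}
\newcommand{\bn}{\mathbf n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\tO}{\widetilde O}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{Sharp asymptotics of KPP fronts in a periodic medium\\ of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a solution of a periodic KPP equation in $\R^n$ with compactly supported initial
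datum converges, in each direction, to one logarithmically delayed pulsating front. For smooth
coefficients we expand the solution to all orders in $t^{-1/2}$ and $\log t$. We compute the
corrections of orders $t^{-1/2}$ and $t^{-1}\log t$ to the position of the front, and neither
depends on the initial datum. With these corrections the convergence holds at the rate $1/t$,
which is optimal.
\end{abstract}

\section{Introduction}

This paper is about the large time behavior of the Cauchy problem
\begin{equation}\label{kpp}
\left\{\begin{array}{ll}
u_t=Lu+f(x,u),&t>0,\ x\in\R^n,\\[2pt]
u(0,x)=u_0(x),&
\end{array}\right.
\qquad Lu=\nabla\cdot(A(x)\nabla u)+b(x)\cdot\nabla u,
\end{equation}
where $n\ge1$. The datum is compactly supported, $0\le u_0\le1$, and $u_0>0$ on a set of positive
measure. The coefficients are $\Z^n$-periodic, $A$ is symmetric and positive definite, and
$A,b\in C^{1,\alpha}(\T^n)$ for some $\alpha\in(0,1)$. The reaction $f\in C^1(\T^n\times[0,1])$
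is of KPP type: the function $g=f_u(\cdot,0)$ is in $C^\alpha(\T^n)$, and
\begin{equation}\label{hyp}
\begin{array}{c}
f(x,0)=f(x,1)=0,\qquad f_u(x,1)<0,\qquad f(x,u)>0\ \text{ for }0<u<1,\\[3pt]
0\le N(x,u):=g(x)u-f(x,u)\le Cu^{1+\alpha}.
\end{array}
\end{equation}
The drift is subject to condition \eqref{pos} below, which is automatic when $b=0$. The equation
$u_t=u_{xx}+g(x)f(u)$ of Hamel, Nolen, Roquejoffre and Ryzhik \cite{HNRR} is a particular case.
Throughout the paper,
\[
\kappa=\frac{n+2}{2}.
\]

\subsubsection*{Results in a homogeneous medium}

For $u_t=u_{xx}+u-u^2$ with step-like data, the level sets are located at
\begin{equation}\label{homog}
2t-\frac32\log t+x_\infty-\frac{3\sqrt\pi}{\sqrt t}+\frac98(5-6\log2)\frac{\log t}{t}
+O\Big(\frac1t\Big).
\end{equation}
The logarithm and the constant are due to Bramson \cite{Br1,Br2}; see \cite{NRR1} for a PDE
proof. The next term was predicted by Ebert and van Saarloos \cite{EvS} and established by Nolen,
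Roquejoffre and Ryzhik \cite{NRR2}. The last one was predicted by Berestycki, Brunet and Derrida
\cite{BBD1,BBD2} and established by Graham \cite{Gr}. Graham also showed that the profile is
deformed at the order $1/t$, and derived an expansion to all orders formally.

In $\R^n$ the delay is $\kappa\log t+O(1)$, by the work of G\"artner \cite{Ga}; see also
\cite{Du}. Roquejoffre, Rossi and Roussier-Michon \cite{RRR} proved that the bounded term
converges to a Lipschitz function of the direction. Liang and Zhen \cite{LZ} recently obtained
curvature bounds for the level sets, and note that no further regularity of this function is
known.

\subsubsection*{Pulsating fronts and results in a periodic medium}

For $q\in\R^n$, let $\gamma(q)$ be the principal eigenvalue of $e^{q\cdot x}(L+g)e^{-q\cdot x}$ on
$\T^n$. Let $\psi_q$ and $\psi_q^*$ be the positive eigenfunctions of this operator and of its
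adjoint, with $\int\psi_q=\int\psi_q\psi_q^*=1$. These objects are analytic in $q$, the Hessian
$\gamma''(q)$ is positive definite, and $\gamma$ grows quadratically at infinity; see \cite{Pi}.
We assume that
\begin{equation}\label{pos}
\gamma(q)>0\quad\text{for all }q\in\R^n.
\end{equation}
If $b=0$, then $\gamma$ is even, so that $\gamma\ge\gamma(0)\ge\min g>0$. Under \eqref{pos} the
\emph{hair-trigger effect} holds \cite{AW,We,BHN}: every nonzero solution of \eqref{kpp} with
values in $[0,1]$ tends to $1$ locally uniformly as $t\to+\infty$.

The minimal speed in a unit direction $e$ is $c^*(e)=\min_{\lambda>0}\gamma(\lambda e)/\lambda$,
and the minimum is reached at a unique $\lambda^*(e)$. We label the directions by the points of
the compact smooth hypersurface
\[
\Sigma=\{\lambda^*(e)e:\ |e|=1\}=\{p\in\R^n:\ p\cdot\nabla\gamma(p)=\gamma(p)\}.
\]
The minimal pulsating front attached to $p\in\Sigma$ is a solution
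$\phi_p(p\cdot x-\gamma(p)t,x)$, where $\phi_p(s,x)$ is periodic in $x$, decreases from $1$ to $0$
in $s$, and is asymptotic to a positive multiple of $se^{-s}\psi_p(x)$ as $s\to+\infty$; see
\cite{BH,Ha,HR}. We normalize it by $\phi_p(0,0)=1/2$. The existence and uniqueness of such a
profile under our assumptions will be recovered in Section~\ref{sec:conv}.

For $n=1$, it is proved in \cite{HNRR} that $u$ lags behind the minimal front by
$\frac{3}{2\lambda^*}\log t+O(1)$, and approaches this front up to a bounded, time-dependent shift.
Lubetzky, Thornett and Zeitouni \cite{LTZ} used branching Brownian motion to show that the shift
converges for the reaction $g(x)u(1-u)$ and the Heaviside datum. For $n\ge2$, Shabani \cite{Sh}
located the front along each ray up to $O(1)$. Results of this precision along the axes of a
periodic lattice are the subject of \cite{HW}. We know of no earlier proof that the shift
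converges in a periodic medium with $n\ge2$, or of any vanishing correction when the medium is
periodic or $n\ge2$.

\subsubsection*{The main results}

We measure the position of a point relative to the front by
\[
S(t,x)=\max_{p\in\Sigma}\big(p\cdot x-\gamma(p)t\big),
\]
and denote by $\bp=\bp(t,x)$ any maximizer. The set $\{S(t,\cdot)\le0\}$ is the Wulff shape of
$c^*$ dilated by $t$. Near its boundary the maximizer is unique, and is normal to the level set
of $S$. The first result needs no assumption beyond those made above.

\begin{thm}\label{th1}
There is a continuous function $s_\infty:\Sigma\to\R$ such that
\[
\lim_{t\to+\infty}\ \sup_{x\in\R^n}\Big|u(t,x)-\phi_{\bp}\big(S(t,x)+\kappa\log t
+s_\infty(\bp),x\big)\Big|=0.
\]
\end{thm}

When $n=1$, $b=0$ and $x>0$, we have $\bp=\lambda^*$ and $S=\lambda^*(x-c^*t)$. Thus the bounded
shift of \cite[Theorem 1.2]{HNRR} can be replaced by a constant.

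To state the next terms, define $D=D(p)>0$ and $D_3=D_3(p)$, for $p\in\Sigma$, by
\[
\gamma((1+\zeta)p)=(1+\zeta)\gamma(p)+D\zeta^2+D_3\zeta^3+O(\zeta^4).
\]
Extend $c^*$ and $1/\lambda^*$ as homogeneous functions of degree one, and set
\[
\mathcal K(\tau,p)=\det\Big(\nabla^2\big(c^*+\tau/\lambda^*\big)(e)\big|_{e^\perp}\Big),
\qquad e=p/|p|,
\]
with $\mathcal K=1$ if $n=1$. For small $\tau$, the convex body $\{S(1,\cdot)\le\tau\}$ has support
function $c^*+\tau/\lambda^*$. Hence $\mathcal K$ is the product of its principal radii of
curvature at the point with normal $e$.

\begin{thm}\label{th2}
Assume that $A$, $b$ and $f$ are $C^\infty$. Then $s_\infty\in C^\infty(\Sigma)$. Set
\begin{align}
X(t,p)&=\kappa\log t+s_\infty(p)+\frac{2\kappa\sqrt\pi}{\sqrt{Dt}}-\mu(p)\frac{\log t}{t},
\nonumber\\
\mu(p)&=\frac{3\kappa}{2D}\Big(1+\kappa(1-2\log2)+\frac{D_3}{2D}\Big)
+\frac\kappa2\,\frac{\partial_\tau\mathcal K(0,p)}{\mathcal K(0,p)}.\label{mu}
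\end{align}
There is a constant $C$ such that
\begin{equation}\label{rate}
\sup_{x\in\R^n}\Big|u(t,x)-\phi_{\bp}\big(S(t,x)+X(t,\bp),x\big)\Big|\le\frac Ct
\quad\text{for all }t\ge1.
\end{equation}
No choice of a function $X(t,p)$ makes the left side of \eqref{rate} $o(1/t)$.
\end{thm}

For instance, the level sets for $u_t=\Delta u+u-u^2$ lie, in the direction $e$, at the distance
\[
2t-\frac{n+2}2\log t+x_\infty(e)-\frac{(n+2)\sqrt\pi}{\sqrt t}
+\frac{n+2}{8}\big(4n+11-6(n+2)\log2\big)\frac{\log t}{t}+O\Big(\frac1t\Big)
\]
from the origin, with $x_\infty$ smooth. This is \eqref{homog} when $n=1$. We deduce
Theorem~\ref{th2} from a complete expansion.

\begin{thm}\label{th3}
Assume that $A$, $b$ and $f$ are $C^\infty$. There are polynomials $\Phi_j(s,x,p,\ell)$ in the
variable $\ell$, with bounded smooth coefficients on $\R\times\T^n\times\Sigma$, such that
$\Phi_0=\phi_p(s+s_\infty(p),x)$ and, for all $M$ and $K$,
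\begin{equation}\label{full}
u(t,x)=\sum_{j=0}^Mt^{-j/2}\,\Phi_j\big(S(t,x)+\kappa\log t,\,x,\,\bp(t,x),\,\log t\big)
+o(t^{-M/2})
\end{equation}
as $t\to+\infty$, uniformly in the region $|S|\le K\log t$.
\end{thm}

This is an expansion of the type predicted in \cite{Gr} for the homogeneous equation on the line.
We do not address the bounds on the powers of $\log t$ that are also predicted there.

The starting point of the proofs is the principle of \cite{HNRR} that the nonlinearity acts as an
absorbing boundary. Near a given direction, the front is flat on the diffusive scale $\sqrt t$. So,
once an exponential factor is removed, $u$ is close to a solution of the heat equation in a
half-space. As in \cite{NRR1}, the boundary condition comes simply from $u\le1$. The same picture
applies to the difference between $u$ and an approximate solution, which we build by matched
asymptotics in the spirit of \cite{NRR2,Gr}. Removing the slowest heat mode of this difference,
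one mode after another, gives Theorem~\ref{th3}. The coefficients are then read from the exact
identity and the singularity analysis of Berestycki, Brunet and Derrida \cite{BBD2}, which we
adapt to a curved front in a periodic medium.

Sections~\ref{sec:conv} and~\ref{sec:exp} reduce Theorems~\ref{th1} and~\ref{th3} to four auxiliary
results. These are proved in Sections~\ref{sec:lin} and~\ref{sec:lem}.
Section~\ref{sec:coef} contains the proof of Theorem~\ref{th2}.

\section{Convergence to a single front: outline of the proof}\label{sec:conv}

We take $t\ge3$ and write $\ell=\log t$ and $\bs=S+\kappa\ell$. The notation $F=\tO(F')$ means
$|F|\le C\ell^CF'$ for some $C$. All estimates are uniform in $p\in\Sigma$.

\subsubsection*{The moving frame}

The vector $\bn(p)=\gamma''(p)p/(2D(p))$ is normal to $\Sigma$, and $p\cdot\bn(p)=1$. By the Lagrange
rule,
\begin{equation}\label{coord}
x=t\nabla\gamma(\bp)+S\,\bn(\bp).
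\end{equation}
Conversely, if $x=t\nabla\gamma(p)+\tau\bn(p)$ and $p,q\in\Sigma$, then
\[
\tau-\big(q\cdot x-\gamma(q)t\big)
=t\big[\gamma(q)-\gamma(p)-(q-p)\cdot\nabla\gamma(p)\big]+O(|\tau|\,|q-p|^2).
\]
Hence there is $c_1>0$ such that, in the cone $|S|\le c_1t$, the maximizer is unique and
nondegenerate, and $(t,S,\bp)$ are smooth coordinates.

Now fix $p\in\Sigma$, and write $\psi=\psi_p$. Choose a matrix $J$ with first row $p$ such that
$J\gamma''(p)J^T=2D\,{\rm Id}$, and set
\[
y=(z,\xi)=J\big(x-t\nabla\gamma(p)\big)\in\R\times\R^{n-1},\qquad\text{so that }\
z=p\cdot x-\gamma(p)t\le S.
\]
Since $J\bn(p)=(1,0)$, in the cone we have $\bp=p$ exactly when $\xi=0$. Moreover, there,
\begin{equation}\label{geom}
S-z\asymp t|\bp-p|^2,\qquad S=z+\frac{|\xi|^2}{4Dt}+O\Big(\frac{|y|^3}{t^2}\Big).
\end{equation}
We call a function \emph{negligible} on a set if it is $O((t+|y|)^{-M})$ there, for every $M$.

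\subsubsection*{The linearized problem}

The functions $E_q=e^{-q\cdot x+\gamma(q)t}\psi_q(x)$ solve $E_t=(L+g)E$. Write
\[
u=E_pv=e^{-z}\psi v,\qquad Pv:=E_p^{-1}(\partial_t-L-g)(E_pv)=v_t-\cL v.
\]
The operator $\cL$ has periodic coefficients and $\cL1=0$. Its invariant probability density on
$\T^n$ is $\nu=\psi_p\psi_p^*$. Equation \eqref{kpp} becomes
\begin{equation}\label{veq}
Pv=-\frac{N(x,u)}{u}\,v,\qquad 0\le\frac{N(x,u)}{u}\le Cu^\alpha.
\end{equation}
By comparison, $u\le CE_q$ for $q$ in any compact set. Note that
\begin{equation}\label{expo}
\frac{E_{p+J^T\theta}}{E_p}=e^{-\theta\cdot y+\Lambda(\theta)t}\,\frac{\psi_{p+J^T\theta}}{\psi},
\qquad\Lambda(\theta)=D|\theta|^2+O(|\theta|^3).
\end{equation}
Taking $q=\bp$, and then $|\theta|=t^{-1/2}$, and using $u\le1$, we get
\begin{equation}\label{apriori}
u\le Ce^{-S},\qquad v\le C\min\big(e^{z},e^{-|y|/\sqrt t}\big).
\end{equation}
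In particular, $v$ and $Pv$ are negligible outside
$\Omega=\{z\ge-\ell^2,\ |y|\le\sqrt t\,\ell^2\}$. We will also use, for small $\delta>0$, the
function $Y_\delta(s,x)=e^{-\delta s}\psi_{(1+\delta)p}/\psi$. By \eqref{expo}, it satisfies
$P[Y_\delta(z,x)]=-\Lambda_\delta Y_\delta$ with a constant $\Lambda_\delta>0$.

Let $\chi(x,\theta)=1+\cdots$ be the second order Taylor polynomial in $\theta$ of
$\psi_{p+J^T\theta}/\psi$. For a smooth function $F(t,y)$, set $F^\sharp=\chi(x,-\nabla_y)F$. Then
\begin{equation}\label{sharp}
PF^\sharp=F_t-D\Delta_yF+\sum_{2j+|\beta|\in\{3,4\}}c_{j\beta}(x)\,\partial_t^j\partial_y^\beta F,
\end{equation}
with periodic coefficients $c_{j\beta}$. Indeed, $PF^\sharp$ is a combination of derivatives of $F$
with periodic coefficients. These are identified by taking $F=e^{\lambda t-\theta\cdot y}$, for
which \eqref{expo} gives $PF^\sharp=(\lambda-D|\theta|^2+O(|\theta|^3+|\lambda||\theta|))F$.
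Let $P^*$ be the adjoint of $P$ for the measure $\nu\,dx\,dt$. The same construction with $\psi_q^*$
gives a corrected function $F^\flat$ such that $P^*F^\flat=-F_t-D\Delta_yF$, up to terms of the form
appearing in \eqref{sharp}.

\begin{lem}\label{lem:bar}
Let $T$ be large and $M_0,M_1\ge0$. Suppose that $|r|\le M_0$ and $Pr\le M_0/T$ in the set
$\{T/2\le t\le T,\ z\ge z_0\}$, and that $r\le M_1$ on the side $z=z_0$. Then
\[
r(T,x)\le M_1+CM_0T^{-1/2}(1+z-z_0)\quad\text{for }z\ge z_0.
\]
\end{lem}

\begin{proof}
Let $\zeta=(z-z_0)/\sqrt T$ and $F=2\zeta-\zeta^2+D(1-t/T)$. For $0\le\zeta\le1$ we have
$PF^\sharp=D/T$ and $F^\sharp=F+O(T^{-1/2})$. Also $F\ge0$, and $F\ge\min(1,D/2)$ when $\zeta=1$ or
$t=T/2$. The maximum principle gives $r\le M_1+CM_0(F^\sharp+CT^{-1/2})$ in this slab.
For $\zeta\ge1$ there is nothing to prove.
\end{proof}

The next proposition, proved in Section~\ref{sec:lin}, will be used at every order. Set
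$G(t,y)=t^{-n/2}e^{-|y|^2/(4Dt)}$.

\begin{prop}\label{prop:lin}
Let $a\ge0$ with $4a\in\Z$. Suppose that $r$ and $Pr$ are negligible outside $\Omega$, and that
\begin{equation}\label{linhyp}
r=\tO\big(t^{-a-1/2}(1+|z|)\big),\qquad
Pr=\tO\big(t^{-a-1/2}\mathbf 1_{|z|\le\ell^2}+t^{-a-3/2}\big).
\end{equation}
Then
\[
r=\mathbf 1_{z>0}\,Q(\nabla_y)G+\tO(t^{-a-1/4}),
\]
where $Q$ is a homogeneous polynomial of degree $2a-n$, odd in its first variable, with bounded
coefficients. We have $Q=0$ unless $2a-n$ is a positive integer. If $2a-n=1$, then
$Q(\nabla_y)G=Zt^{-1}zG$, where
\begin{equation}\label{Z}
Z=\frac{c_0}{D}\lim_{t\to+\infty}\int r\,z^\flat\nu\,dx,\qquad c_0=\det\big(2\pi\gamma''(p)\big)^{-1/2},
\end{equation}
and the limit is uniform in $p$.
\end{prop}

\subsubsection*{The leading order in the diffusive zone}

We claim that there is a positive continuous function $Z$ on $\Sigma$ such that
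\begin{equation}\label{lead}
v=Z(p)\,t^{-\kappa}z_+\,e^{-|y|^2/(4Dt)}+\tO(t^{-\kappa+1/4}).
\end{equation}
Suppose that $v=\tO(t^{-a})$, as is true for $a=0$. Lemma~\ref{lem:bar} with $z_0=-\log^2T$ gives
the first bound in \eqref{linhyp} for $r=v$. The second one follows from \eqref{veq} and
$u\le Ce^{-z}$. So Proposition~\ref{prop:lin} allows us to increase $a$ by $1/4$ as long as $Q=0$.
At $a=(n+1)/2$ we obtain \eqref{lead} with $Z\ge0$, and $Z$ is continuous by \eqref{Z}.

Assume that $Z(p)=0$, and continue the iteration. Each subsequent $Q$ satisfies
$Q(\nabla)G\ge0$ for $z>0$, because $v\ge0$. On the other hand $\int_{z>0}z\,Q(\nabla)G\,dy=0$,
because $Q$ is odd in its first variable and of degree at least $2$. Hence every $Q$ vanishes, and
$v$ is negligible everywhere. Then $I(t)=\int v\,(z^\flat)_+\nu\,dx$ tends to $0$. But
$P^*z^\flat=0$, so that $P^*(z^\flat)_+\le0$. Where $z^\flat>0$ we have $u\le Cv$, and thus
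$N(x,u)/u\le Ct^{-2}$. It follows that $I'\ge-Ct^{-2}I$. As $I>0$, this is a contradiction.

\subsubsection*{From the diffusive zone to the front}

Let $T$ be large, $\rho=T^{1/3}$, $s=z+\kappa\log T$ and $V=T^\kappa v$, so that $u=e^{-s}\psi V$.
Consider the box
\[
\mathcal Q=\{0\le s\le\rho,\ |\xi|\le\rho,\ T-\rho^2\le t\le T+\rho\}.
\]
By \eqref{lead}, $|V-Zs|\le\epsilon_T\rho$ in $\mathcal Q$, with $\epsilon_T\to0$. On the side $s=0$
we have $0\le V\le C$. Let
\[
F=\rho^{-1}\big(|\xi|^2+T+\rho-t+C_1s(2\rho-s)\big).
\]
If $C_1$ is large, then $PF^\sharp\ge0$, and $F\ge\rho$ on the rest of the parabolic boundary of
$\mathcal Q$. Moreover, $F\ge0$ and $F^\sharp=F+O(1)$ in $\mathcal Q$. Since $PV\le0$, we obtain
$V\le Zs^\sharp+C+\epsilon_TF^\sharp$.

For a lower bound, fix a small $\delta<\alpha$. At the points where $V\le Zs$, \eqref{veq} gives
$PV\ge-C_2\Lambda_\delta Y_\delta(s,x)$ for some $C_2$. Choose $C_3$ so large that
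\[
\underline V:=Zs^\sharp+C_2Y_\delta(s,x)-C_3-\epsilon_TF^\sharp\le Zs-\epsilon_TF\quad\text{in }\mathcal Q.
\]
Then $V\ge\underline V$ on the parabolic boundary, and $P(V-\underline V)\ge0$ wherever
$V<\underline V$. So $V\ge\underline V$ in $\mathcal Q$. Together, the two bounds give
\begin{equation}\label{match}
\big|e^su/\psi-Zs\big|\le C+C\epsilon_Ts\quad\text{for }0\le s\le\rho,\ |\xi|\le\sqrt\rho,\ |t-T|\le\rho.
\end{equation}
Taking $T=t$ and $p=\bp(t,x)$, and using \eqref{apriori} when $\bs\ge t^{1/3}$, we find in particular
\begin{equation}\label{ahead}
u\le Ce^{-\bs/2}.
\end{equation}
The limits of $u$ are identified by the following variant of the Liouville lemma of \cite{HNRR},
proved in Section~\ref{sec:lem}.

\begin{lem}\label{lem:liou}
Given $p\in\Sigma$ and $Z>0$, the equation in \eqref{kpp} has at most one solution $0\le U\le1$ on
$\R\times\R^n$ such that $U\sim Zze^{-z}\psi$ uniformly as $z\to+\infty$. Such a solution has the form
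$\Phi(z,x)$, where $\Phi$ is periodic in $x$, $\Phi_s<0$ and $\Phi(-\infty,\cdot)=1$.
\end{lem}

\subsubsection*{Proof of Theorem~\ref{th1}}

Let $t_j\to+\infty$, with $\bs(t_j,x_j)$ bounded and $p_j=\bp(t_j,x_j)\to p$. Apply \eqref{match} with
$T=t_j$ in the frame of $p_j$. Choose $k_j\in\Z^n$ with $x_j-k_j$ bounded, and let $t_j'=t_j+O(1)$ be
the time at which $s$ vanishes at $k_j$. Along a subsequence, $u(\cdot+t_j',\cdot+k_j)$ converges
locally uniformly to an entire solution to which Lemma~\ref{lem:liou} applies, with $Z=Z(p)$. The
limit is thus a uniquely determined front $\Phi(z,x,p)$, and
\begin{equation}\label{Phi}
\big|e^s\Phi(s,x,p)/\psi_p(x)-Z(p)s\big|\le C\quad\text{for }s\ge0.
\end{equation}
By \eqref{coord}, every $p$ occurs in this way. By \eqref{Phi} and uniqueness, $\Phi$ is continuous in
$p$. By \eqref{Phi} and the hair-trigger effect, its limits as $s\to\pm\infty$ are uniform in $(x,p)$.
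Define $s_\infty$ by $\Phi(-s_\infty(p),0,p)=1/2$. Then $s_\infty$ is continuous and
$\Phi(s,x,p)=\phi_p(s+s_\infty(p),x)$.

We have shown that $u-\Phi(\bs,x,\bp)\to0$ uniformly on $\{|\bs|\le s_0\}$, for every $s_0$. On
$\{\bs\ge s_0\}$ both terms are small when $s_0$ is large, by \eqref{ahead}. Finally, for large $t$,
$\bs$ decreases in $t$ at a rate bounded above and below by positive constants. If $|x|$ is large,
then at the time $t(x)$ when $\bs(t,x)=0$ we have $u\ge c>0$ in the unit ball around $x$. If
$\bs(t,x)\le-s_0$, then $t-t(x)\ge s_0/C$, and the hair-trigger effect shows that $u(t,x)$ is close
to $1$, uniformly. For bounded $x$ it applies directly. \qed

\section{The complete expansion: outline of the proof}\label{sec:exp}

In this section the coefficients are smooth. We write $N=u^2\widetilde N(x,u)$, and extend
$\widetilde N$ smoothly to $u\in\R$ with compact support. Again $p$ is fixed, and
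$\Phi=\Phi(\cdot,\cdot,p)$. The degrees of all polynomials below are bounded independently of $p$.

\subsubsection*{The linearization around the front}

For a function $\varphi(s,x)$ on the cylinder $\cC=\R\times\T^n$, define $P_0$ by
$(P_0\varphi)(z,x)=P[\varphi(z,x)]$. We regard $s^\sharp$ and $(s^2)^\sharp$ as functions on $\cC$. They
satisfy $P_0s^\sharp=0$ and $P_0(s^2)^\sharp=-2D$. Set
\[
\Psi=e^s\Phi/\psi,\qquad h=-e^s\Phi_s/\psi>0,\qquad \cA=P_0+N_u(x,\Phi),\qquad
\omega_\delta=\min(e^s,e^{-\delta s}).
\]
Then $\cA h=0$. Fix a smooth nondecreasing $H(s)$, equal to $0$ for $s\le0$ and to $1$ for $s\ge1$. Let
$\cI$ be the class of smooth functions on $\cC$ which, for some $\delta>0$, are $O(\omega_\delta)$
together with each derivative. Let $\cI^+$ consist of the sums $H\Pi+\varphi$, where $\varphi\in\cI$ and
$\Pi$ is a polynomial in $s$ with smooth periodic coefficients. The next lemma is proved in
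Section~\ref{sec:lem}.

\begin{lem}\label{lem:inner}
{\rm(i)} We have $\Psi=H(Zs^\sharp+c_*)+\varphi_*$, with $c_*\in\R$ and $\varphi_*\in\cI$.

\noindent{\rm(ii)} For each $F\in\cI$ there are $c\in\R$ and $\varphi\in\cI$ such that $\cA(cH+\varphi)=F$.

\noindent{\rm(iii)} The kernel of $\cA$ in $\cI^+$ is spanned by $h$.

\noindent{\rm(iv)} For small $\delta>0$ there is a function $h_1\asymp\min(e^s,1+s_+)$ such that
$\cA h_1=\omega_\delta$ and $|\nabla h_1|\le Ch_1$.
\end{lem}

\subsubsection*{The approximate solutions}

We now take the curvature of the front into account, and set
\[
\eps=t^{-1/2},\qquad\sigma=\eps\xi,\qquad m=t^{-\kappa}e^{-|\sigma|^2/(4D)},\qquad s=z-\log m,
\qquad\eta=\eps s.
\]
If $v=mV$, then $u=e^{-s}\psi V$, and the equation reads
\[
\cR(V):=m^{-1}P(mV)+e^{-s}\psi V^2\widetilde N(x,e^{-s}\psi V)=0.
\]
On functions of $(s,x,\sigma,t)$, the chain rule gives $m^{-1}Pm=P_0+\eps P_1+\eps^2P_2$. Here $P_1$ and
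$P_2$ are polynomials in $\partial_s$, $\nabla_x$, $\nabla_\sigma$, $t\partial_t$, with coefficients that
are periodic in $x$ and polynomial in $\sigma$.

An \emph{inner term of order $j$} is $\eps^j\varphi$, where $\varphi$ is a polynomial in $(\sigma,\ell)$
with coefficients in $\cI$. An \emph{outer term of order $j$} is $\eps^jH(s)W(\eta,x,\sigma,\ell)$, where
$W$ is a polynomial in $(\sigma,\ell)$ whose coefficients, multiplied by $e^{\eta^2/(8D)}$, are Schwartz
functions on $[0,+\infty)\times\T^n$. Let $V$ be a finite sum of such terms, of orders at least $-1$.
Expanding each $W$ at $\eta=0$ and putting $\eta=\eps s$ gives a formal series $\sum\eps^j\Psi_j$, where
$\Psi_j$ is a polynomial in $(\sigma,\ell)$ with coefficients in $\cI^+$. We call $V$ \emph{admissible} if
$\Psi_{-1}=0$ and $\Psi_0=\Psi$. In that case, for $\sigma=\tO(1)$,
\begin{equation}\label{taylor}
V-\sum_{j=0}^M\eps^j\Psi_j=\tO\big(\eps^{M+1}\min(1,e^s)(1+s_+)^{M+2}\big).
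\end{equation}

For admissible $V$, the residual $\cR(V)$ is a finite sum of outer terms plus an asymptotic series of
inner terms. The outer terms come from applying $m^{-1}Pm$ to those of $V$, with no derivative falling
on $H$. The terms containing $H'$ or $H''$, and the nonlinear term, expand into inner terms by Taylor's
formula and \eqref{taylor}, with a remainder $\tO(\eps^{M+1}\omega_{1/2})$ after order $M$. We say that
$V$ has \emph{accuracy $j$} if the inner terms of $\cR(V)$ have order at least $j$, and its outer terms
have order at least $j+1$. Then
\begin{equation}\label{resid}
\cR(V)=\tO\big(\eps^j\min(1,e^s)\big)\quad\text{for }\sigma=\tO(1).
\end{equation}
When the outer terms of $\cR(V)$ have order at least $j+1$, its inner terms up to order $j$ are those
of the formal series $\cR(\sum\eps^i\Psi_i)$. The term of order $0$ vanishes, since $\Phi$ is a front.
The term of order $i\ge1$ is $\cA\Psi_i$ plus an expression in $\Psi_0,\dots,\Psi_{i-1}$.

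If $W$ does not depend on $x$, then $m\eps^jW$ is a function of $(t,y)$, and we define
\[
\langle\eps^jW\rangle=H(s)\,m^{-1}(m\eps^jW)^\sharp.
\]
A derivative in $y$ raises the order by one, and a derivative in $t$ raises it by two. Hence
$\langle\eps^jW\rangle$ equals $\eps^jHW$ plus outer terms of higher order. By \eqref{sharp}, its
contribution to the outer part of the residual is $\eps^{j+2}H\,\mathcal H_jW$ plus terms of higher
order, where
\[
\mathcal H_j=\partial_\ell-D\partial_\eta^2-\frac\eta2\partial_\eta-D\Delta_\sigma
+\frac\sigma2\cdot\nabla_\sigma-\frac{j+3}{2}.
\]
We have $\mathcal H_{-1}(\eta e^{-\eta^2/(4D)})=0$. So, by Lemma~\ref{lem:inner}(i), the function
\begin{equation}\label{V0}
V_0=\big\langle\eps^{-1}Z\eta e^{-\eta^2/(4D)}\big\rangle+\big\langle c_*e^{-\eta^2/(4D)}\big\rangle+\varphi_*
\end{equation}
is admissible and has accuracy $1$.

\begin{lem}\label{lem:improve}
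Let $V$ be admissible with accuracy $j\ge1$. One can reach accuracy $j+1$, without changing
$\Psi_0,\dots,\Psi_{j-1}$ or losing admissibility, by adding terms of order at least $j-1$. If $\cR(V)$
has no outer term of order $j+1$, the added terms have order at least $j$.
\end{lem}

\begin{proof}
First, the problem $\mathcal H_iW=R$, $W|_{\eta=0}=0$, can always be solved within the class of outer
profiles independent of $x$. Indeed, expand in the Hermite polynomials that diagonalize
$-D\Delta_\sigma+\frac\sigma2\cdot\nabla_\sigma$, and conjugate by $e^{\eta^2/(8D)}$. We are left with
$\partial_\ell+\mathcal B$, where $\mathcal B=-D\partial_\eta^2+\eta^2/(16D)+{\rm const}$ is a harmonic
oscillator on the half-line with the Dirichlet condition. On $\ker\mathcal B$ we integrate in $\ell$. On
the orthogonal complement, $\mathcal B^{-1}$ preserves the Schwartz class, and we apply
$\sum_k(-\partial_\ell)^k\mathcal B^{-k-1}$, which is a finite sum on polynomials in $\ell$.

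Let $\eps^{j+1}HR$ be the outer term of order $j+1$ of $\cR(V)$, and $\bar R=\int_{\T^n}R\nu\,dx$. Solve
\[
\mathcal H_{j-1}W=-\bar R,\quad W|_{\eta=0}=0,\qquad\text{and}\qquad\cL\widetilde W=R-\bar R
\ \text{ on }\T^n,\quad\int_{\T^n}\widetilde W\,dx=0.
\]
Adding $\langle\eps^{j-1}W\rangle+\eps^{j+1}H\widetilde W$ to $V$ removes this term. It does not change
$\Psi_i$ for $i<j$, because $W$ vanishes at $\eta=0$. So the inner part of the residual now starts with
some $\eps^jF$. By Lemma~\ref{lem:inner}(ii), we can solve $\cA(cH+\varphi)=-F$, with $c$ and $\varphi$
polynomial in $(\sigma,\ell)$. Adding $\eps^j\varphi+\langle\eps^jc\,e^{-\eta^2/(4D)}\rangle$ changes $\Psi_j$
by $cH+\varphi$, which removes $\eps^jF$. The outer terms that this creates in the residual have order
at least $j+2$.
\end{proof}

\subsubsection*{From the approximate solutions to the true solution}

Given an admissible $V$, let $v^{app}=\vartheta\big(y/(\sqrt t\,\ell^2)\big)\,mV$, where $\vartheta$ is a
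smooth cutoff, equal to $1$ in the ball of radius $2$ and supported in the ball of radius $3$. Then
$v^{app}=\tO(\min(1,e^z))$. Both $v^{app}$ and $Pv^{app}$ are negligible outside $\Omega$: for
$|y|\ge\sqrt t\,\ell^2$, either $m$ or each term of $V$ is negligible, along with its derivatives. The
following lemma, proved in Section~\ref{sec:lem}, says that the front absorbs the error. Note that $N$
need not be monotone in $u$.

\begin{lem}\label{lem:absorb}
Let $a\ge0$, and let $V$ be admissible with accuracy at least $2a+3$. If $r=v-v^{app}$ is
$\tO(t^{-a})$, then $r$ satisfies \eqref{linhyp}.
\end{lem}

We claim that for each $a\ge\kappa-1/4$ with $4a\in\Z$ there is an admissible $V$, of accuracy at least
$2a+3$, such that $v-v^{app}=\tO(t^{-a})$.

For $a=\kappa-1/4$, start from \eqref{V0} and apply Lemma~\ref{lem:improve} repeatedly. The added terms
have order at least $0$, and $s-z=\tO(1)$ on the support of $v^{app}$. So the claim follows from
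\eqref{lead}.

Suppose that the claim holds for $a$. By Lemma~\ref{lem:absorb}, Proposition~\ref{prop:lin} applies to
$r=v-v^{app}$. If $Q=0$, we only have to raise the accuracy. Otherwise $i=2a-n-1$ is a positive
integer, and
\[
Q(\nabla)G=m\,\eps^{i-1}W(\eps z,\sigma),\qquad\mathcal H_{i-1}W=0,\qquad W|_{\eta=0}=0.
\]
Add $\langle\eps^{i-1}W\rangle$ to $V$. The sum has accuracy $i$, and its residual has no outer term of
order $i+1$. By Lemma~\ref{lem:improve}, any accuracy can then be reached by adding terms of order at
least $i$. Altogether, $v^{app}$ has changed by $\mathbf 1_{z>0}Q(\nabla)G+\tO(t^{-a-1/2})$. This proves
the claim for $a+1/4$.

Each $\Psi_j$ is modified only finitely many times in this process, and we keep the notation $\Psi_j$
for its final value. Taking $a$ large and using \eqref{taylor}, we obtain, for all $M$ and $K$,
\begin{equation}\label{local}
u=\sum_{j=0}^M\eps^je^{-s}\psi\,\Psi_j(s,x,\sigma,\ell)+\tO(\eps^{M+1})
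\quad\text{for }|s|\le K\ell,\ |\sigma|\le K.
\end{equation}

\subsubsection*{Proof of Theorem~\ref{th3}}

Define
\begin{equation}\label{Phij}
\Phi_j(s,x,p,\ell)=\sum_k\ell^k\,\Phi_{jk}(s,x,p):=e^{-s}\psi_p(x)\,\Psi_j(s,x,0,\ell).
\end{equation}
The functions $\Phi_{jk}$ are bounded. For $p=\bp(t,x)$ we have $\sigma=0$ and $s=\bs$, so \eqref{local}
gives \eqref{full}. It remains to prove the smoothness in $p$. We do so by comparing the expansions
made in neighboring directions.

Work in a chart of $\Sigma$. By \eqref{coord}, $y/t$ is a smooth function of $\bp$ and
$\eps^2(\bs-\kappa\ell)$, which vanishes at $(p,0)$. We have $\sigma=\eps^{-1}\xi/t$. By \eqref{geom},
$\eps^2(s-\bs)$ is a smooth function of $y/t$ vanishing to third order. Hence Taylor's formula turns
\eqref{local} into
\begin{equation}\label{reexp}
u=\sum_{0\le j+|\beta|\le M}\ \sum_k\eps^j\ell^k(\bp-p)^\beta c^{\,p}_{jk\beta}(\bs,x)+\tO(\eps^{M+1})
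\quad\text{for }|\bp-p|\le3\eps,\ |\bs|\le K.
\end{equation}
The sum is finite, and we allow $j<0$. Since $\sigma$ and $s-\bs$ vanish when $\bp=p$, we have
$c^{\,p}_{jk0}=\Phi_{jk}(\cdot,\cdot,p)$. Each $c^{\,p}_{jk\beta}$ is a combination of derivatives of the
coefficients of \eqref{local}, multiplied by powers of $s$. So this function and each of its derivatives
in $(s,x)$ is bounded by
\begin{equation}\label{tame}
C(1+|s|)^C\min(1,e^{-s}).
\end{equation}

Fix $(s,x_0)\in\cC$, and call a pair $(t,q)$ \emph{attained} if $\bs(t,x)=s$ and $\bp(t,x)=q$ for some
$x\in x_0+\Z^n$. Given any $(t,q)$ with $t$ large, move the corresponding point \eqref{coord} to the
nearest point of $x_0+\Z^n$, and adjust the time to restore the value of $\bs$. This produces an attained
pair $(t+O(1),q+O(1/t))$.

Let $|p'-p|=\delta$ be small, and put $t=\tau\delta^{-2}$ and $\bp=p'+\delta\theta$, with $1\le\tau\le2$ and
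$|\theta|\le1$. The attained pairs are $O(\delta)$-dense in the variables $(\tau,\theta)$. At these pairs,
the sums \eqref{reexp} for $p$ and for $p'$ differ by $\tO(\delta^{M+1})$. Their difference lies in a fixed
finite-dimensional space, spanned by linearly independent functions
$\tau^{-j/2}(\log\tau)^k\theta^\beta$. So all its coefficients are $\tO(\delta^{M+1})$. Setting $\theta=0$,
and passing from the powers of $\log\tau$ to those of $\ell$, we find for $0\le j\le M$
\[
\Phi_{jk}(s,x_0,p')=\sum_{|\beta|\le M-j}c^{\,p}_{jk\beta}(s,x_0)(p'-p)^\beta+O\big(|p'-p|^{M-j+1/2}\big),
\]
uniformly in $p$ and $p'$. A function with such uniform polynomial approximations is of class $C^{M-j}$,
and the approximations are its Taylor polynomials \cite{Ca}. As $M$ is arbitrary, $\Phi_{jk}$ is smooth,
and all its derivatives in $(s,x,p)$ obey bounds of the form \eqref{tame}. \qed

\section{Proof of Proposition~\ref{prop:lin}}\label{sec:lin}

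The assumptions imply that $r=\tO(t^{-a})$. Fix a point $(T,x_1)$ with $T$ large. Let $y_1=(z_1,\xi_1)$
be its moving coordinates, and let $\tau=\sqrt T$. In this section $\tO$ allows powers of $\log T$. If
$z_1\le\sqrt\tau\log^2T$, then $r(T,x_1)=\tO(T^{-a-1/4})$. The same bound holds for
$\mathbf 1_{z>0}Q(\nabla)G$ at this point, for any $Q$ as in the statement, because $Q(\nabla)G$ is odd in
$z$. So we may assume that $z_1\ge\sqrt\tau\log^2T$.

\subsubsection*{Reduction to an average}

Let $\mathsf K(\tau,x_1,x)$ be the heat kernel of $\cL$ on $\R^n$. We use the local limit theorem
\begin{equation}\label{llt}
\mathsf K(\tau,x_1,x)=c_0\,\nu(x)\,G\big(\tau,J(x_1-x-\tau\nabla\gamma(p))\big)+O(\tau^{-(n+1)/2}),
\qquad\tau\ge1.
\end{equation}
We recall its classical proof by Bloch waves. The kernel
\[
\mathsf K_\theta(\tau,x_1,x)=\sum_{k\in\Z^n}e^{i\theta\cdot(x_1-x-k)}\mathsf K(\tau,x_1,x+k),
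\qquad\theta\in[-\pi,\pi]^n,
\]
is the heat kernel of $e^{i\theta\cdot x}\cL e^{-i\theta\cdot x}$ on $\T^n$. Since $\mathsf K>0$ has unit
mass, $\sup_{x_1}\int_{\T^n}|\mathsf K_\theta(1,x_1,x)|\,dx<1$ for $\theta\ne0$. So $\mathsf K_\theta$ decays
exponentially in $\tau$ away from $\theta=0$. Near $\theta=0$, perturbation of the simple principal
eigenvalue gives $\mathsf K_\theta=e^{\tau(\gamma(p+i\theta)-\gamma(p))}(\nu(x)+O(|\theta|))+O(e^{-c\tau})$.
Fourier inversion in $\theta$ yields \eqref{llt}.

Write Duhamel's formula for $r(T,x_1)$ on $[T-\tau,T]$. The solutions \eqref{expo} with
$|\theta|=\tau^{-1/2}$, together with Chebyshev's inequality, show that during this time the kernel gives
mass $O(T^{-M})$ to the set $|y-y_1|\ge\frac12\sqrt\tau\log^2T$, for every $M$. This set contains
$\{z\le\ell^2\}$, so the source contributes $\tO(\tau T^{-a-3/2})$. On the complement we apply \eqref{llt}.
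Define
\[
\cM_F(t)=\int r\,F^\flat\nu\,dx,\qquad
F_*(t,y)=G(T-t,y_1-y)-G\big(T-t,y_1-(-z,\xi)\big).
\]
At $t=T-\tau$ the reflected term contributes $O(T^{-M})$, and the correctors contribute
$\tO(T^{-a}\tau^{-1/2})$. Hence
\begin{equation}\label{avg}
r(T,x_1)=c_0\,\cM_{F_*}(T-\tau)+\tO(T^{-a-1/4}).
\end{equation}

\subsubsection*{The evolution of the averages}

Let $F$ be odd in $z$, with $F_t+D\Delta F=0$. By the adjoint version of \eqref{sharp},
\begin{equation}\label{dM}
|\cM_F'(t)|\le C\int|Pr|\,|F^\flat|\,dx+C\int|r|\big(|\nabla^3F|+|\nabla^4F|\big)dx.
\end{equation}
In the layer $|z|\le\ell^2$ we use oddness to bound $|F|$ by $\ell^2$ times the supremum of $|F_z|$ across
the layer. For $F=F_*$ and $T/2\le t\le T-\tau$, this gives
\[
\cM_{F_*}'=\tO\big(T^{-a-1/2}(T-t)^{-1}+T^{-a-3/2}+T^{-a}(T-t)^{-3/2}\big).
\]
Consequently,
\begin{equation}\label{late}
\cM_{F_*}(T-\tau)=\cM_{F_*}(T/2)+\tO(T^{-a-1/4}).
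\end{equation}

Next, suppose that $|\nabla^jF|\le Ct^{(k-j)/2}(1+|y|/\sqrt t)^k$ for $0\le j\le4$. Then \eqref{linhyp} and
\eqref{dM} give, up to powers of $\log t$,
\begin{equation}\label{mom}
\cM_F=\tO\big(t^{(n+k)/2-a}\big),\qquad\cM_F'=\tO\big(t^{(n+k)/2-a-3/2}\big).
\end{equation}
Define polynomials $F_\beta$ by $e^{-\theta\cdot y-D|\theta|^2t}=\sum_\beta\theta^\beta F_\beta(t,y)$, and let
$d=\max(0,\lceil2a-n\rceil)$. The Taylor expansion of $F_*$ at $(t,y)=(0,0)$ reads
\[
F_*=2\sum_{|\beta|\le d,\ \beta_1\text{ odd}}\partial^\beta G(T,y_1)\,F_\beta+T^{-(n+d+1)/2}\widetilde F.
\]
Estimates \eqref{mom} apply to $F_\beta$ with $k=|\beta|$. For $t\le T/2$ they apply to $\widetilde F$ with
$k=d+1$. Since $d\ge2a-n$, integration in time shows that the last term contributes $\tO(T^{-a-1/2})$ to
$\cM_{F_*}(T/2)$.

In the sum we have $|\beta|<2a-n+1$, so $\cM'_{F_\beta}$ is integrable and
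\[
\cM_{F_\beta}(t)=m_\beta+\tO\big(t^{(n+|\beta|)/2-a-1/2}\big)
\]
for some constant $m_\beta$. If $|\beta|<2a-n$, then $m_\beta=0$ by the first bound in \eqref{mom}. Therefore
\[
\cM_{F_*}(T/2)=2\sum_{|\beta|=d,\ \beta_1\text{ odd}}m_\beta\,\partial^\beta G(T,y_1)+\tO(T^{-a-1/2}).
\]
If $d>2a-n$, this sum is $O(T^{-a-1/4})$, because $4a\in\Z$. Together with \eqref{avg} and \eqref{late},
this proves the proposition. Formula \eqref{Z} follows from $F_{(1,0,\dots,0)}=-z$. \qed

\section{Proofs of Lemmas~\ref{lem:liou}, \ref{lem:inner} and~\ref{lem:absorb}}\label{sec:lem}

We will use the maximum principle behind the front in the following form. Suppose that a bounded
function satisfies $w_t-Lw+c(t,x)w\ge0$ in $\{t\in\R,\ z\le-s_0\}$, with $\inf c>0$. If $w\ge0$ on
$\{z=-s_0\}$, then $w\ge0$. Since $f_u(x,1)<0$, this applies to the difference of two solutions close to
$1$, and to the linearization around such a solution.

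\subsubsection*{Proof of Lemma~\ref{lem:liou}}

We slide in time, as in \cite{HNRR}. Let $U_1$ and $U_2$ be two such solutions. By the hair-trigger
effect, $U_i\to1$ uniformly as $z\to-\infty$, and $\inf_{z\le s_0}U_i>0$ for each $s_0$. The translations
\begin{equation}\label{transl}
(t,x)\mapsto\big(t+p\cdot k/\gamma(p),\,x+k\big),\qquad k\in\Z^n,
\end{equation}
preserve $z$ and the equation. Passing to limits along them and using the strong maximum principle, we
see that $\sup_{|z|\le s_0}U_i<1$.

Fix $\tau_0>0$, and write $U_1^\tau=U_1(\cdot+\tau,\cdot)$. The two solutions have the same asymptotics at
$z=+\infty$, and $U_1$ is bounded away from $0$ on left half-spaces. So there are $c>0$ and a large $s_0$
such that
\begin{equation}\label{gap}
U_1^\tau\ge(1+c)U_2\quad\text{in }\{z\ge s_0\},\ \text{ for all }\tau\ge\tau_0.
\end{equation}
By \eqref{gap} and the maximum principle behind the front, for $\tau\ge\tau_0$ the inequality
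$U_1^\tau\ge U_2$ holds everywhere as soon as it holds in $\{|z|\le s_0\}$. This is the case for large
$\tau$. Let $\tau^*\ge\tau_0$ be the least such $\tau$.

If $\tau^*>\tau_0$, then $\inf_{|z|\le s_0}(U_1^{\tau^*}-U_2)=0$, by uniform continuity. A limit along
\eqref{transl} produces two ordered positive solutions that touch. They coincide at all earlier times,
contrary to \eqref{gap}. So $\tau^*=\tau_0$.

As $\tau_0$ is arbitrary and the roles can be exchanged, $U_1=U_2$, and this solution is nondecreasing in
$t$. The strong maximum principle gives $U_t>0$. By uniqueness, $U$ is invariant under \eqref{transl},
which means that it is a function of $(z,x)\in\R\times\T^n$. \qed

\subsubsection*{Proof of Lemma~\ref{lem:inner}}

{\bf Bounded solutions converge exponentially.} Let $\varphi$ be bounded on $\{s\ge0\}\subset\cC$, with
$|P_0\varphi|\le Ce^{-\delta s}$. We claim that $\varphi=c+O(e^{-\delta's})$ for some $c\in\R$ and
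$\delta'>0$. Apply the maximum principle to $\pm\varphi+CY_\delta-\epsilon s^\sharp$ and let $\epsilon\to0$.
This gives
\[
O(s_0):=\mathop{\rm osc}_{s\ge s_0}\varphi\le\mathop{\rm osc}_{s=s_0}\varphi+Ce^{-\delta s_0}.
\]
Because $\gamma(p)>0$, any ordered pair of points of $\{s_0+1\}\times\T^n$ can be lifted to two points of the
hyperplane $\{z=s_0+1\}$ in space-time, at a bounded distance from each other, with the second one at
least one unit of time later. So the parabolic Harnack inequality, applied to
$\tilde\varphi=\varphi-\inf_{s\ge s_0}\varphi$, yields
\[
\max_{s=s_0+1}\tilde\varphi\le C\min_{s=s_0+1}\tilde\varphi+Ce^{-\delta s_0}.
\]
Hence $O(s_0+1)\le(1-1/C)\,O(s_0)+Ce^{-\delta s_0}$, and the claim follows. No arithmetic condition on the
direction is needed.

By \eqref{Phi}, the claim applies to $\Psi-Zs^\sharp$. With parabolic regularity, this proves (i). In
particular, $h=\Psi-\Psi_s=Zs^\sharp+O(1)$ as $s\to+\infty$.

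\medskip\noindent{\bf Uniqueness.} Let $\cA\varphi=0$ and $|\varphi|\le C\min(1,e^s)$, and fix a large $s_0$.
Suppose that $\varphi$ is positive somewhere in $\{s\ge-s_0\}$. Then $\varphi/h$ reaches a positive maximum
$\lambda$ on this set. By the maximum principle behind the front, applied to
$e^{-s}\psi(\lambda h-\varphi)$, we have $\varphi\le\lambda h$ everywhere. The strong maximum principle gives
$\varphi=\lambda h$, which is impossible since $h$ is unbounded. So $\varphi\le0$ in $\{s\ge-s_0\}$, and then
everywhere. By symmetry, $\varphi=0$.

\medskip\noindent{\bf Existence.} Let $\bar\varphi>0$ be smooth, equal to $e^s/\psi$ near $s=-\infty$ and to
$1-Y_\delta$ near $s=+\infty$. We have $\cA(e^s/\psi)=-f_u(x,\Phi)e^s/\psi$, and $N_u(x,\Phi)=O(se^{-s})$ at
$+\infty$. Thus $\cA\bar\varphi\ge c\,\omega_\delta$ for large $|s|$. Choose a smooth compactly supported
$\vartheta(s)\ge0$ such that $(\cA+\vartheta)\bar\varphi\ge c\,\omega_\delta$ on $\cC$.

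Duhamel's integral from $t=-\infty$ then defines a right inverse $\mathcal T$ of $\cA+\vartheta$ on the space
of continuous functions $F=O(\omega_\delta)$ on $\cC$, and
$|\mathcal TF|\le C\|F/\omega_\delta\|_\infty\,\bar\varphi$. The operator $\vartheta\mathcal T$ is compact on
this space, by parabolic regularity. The operator $\cA\mathcal T={\rm Id}-\vartheta\mathcal T$ is injective,
by the uniqueness just proved. So it is invertible, and $\cA\varphi=F$ has a solution with
$|\varphi|\le C\|F/\omega_\delta\|_\infty\,\bar\varphi$.

The constant is uniform in $p$. Otherwise there would be $p_j\to p$ and solutions with
$\|\varphi_j/\bar\varphi\|_\infty=1$ and $\|F_j/\omega_\delta\|_\infty\to0$. Since
$\varphi_j=\mathcal T(F_j+\vartheta\varphi_j)$, they would not tend to zero on the support of $\vartheta$, and
their limit would contradict uniqueness.

Statement (ii) now follows from the first step and parabolic regularity. For (iv), solve
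$\cA\varphi=\omega_\delta$ and take $h_1=\varphi+Ch$ with $C$ large. The lower bound for very negative $s$
comes from comparison with a small multiple of $e^s/\psi$ behind the front.

\medskip\noindent{\bf The kernel in $\cI^+$.} If $\cA(H\Pi+\varphi)=0$, then $P_0\Pi=0$. The leading coefficient
of $\Pi$ is annihilated by $\cL$, so it is constant. Suppose that $\deg\Pi\ge2$. After differentiating in
$s$, we may assume that $\Pi=s^2+O(|s|+1)$. Then $\Pi-(s^2)^\sharp$ has degree at most one, and its image
under $P_0$ is $2D$. Its coefficient of $s$ is again constant. Subtracting a multiple of $s^\sharp$ leaves a
periodic function $\Pi_0(x)$ with $-\cL\Pi_0=2D$, which is impossible. So $\deg\Pi\le1$, and
$H\Pi+\varphi$ differs from a multiple of $h$ by $O(\min(1,e^s))$. Uniqueness gives (iii). \qed

\subsubsection*{Proof of Lemma~\ref{lem:absorb}}

Let $u^{app}=E_pv^{app}$. In the region $|y|\le2\sqrt t\,\ell^2$, \eqref{resid} gives
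\begin{equation}\label{req}
(P+B)r=\tO\big(t^{-a-3/2}\min(1,e^s)\big),\qquad B=\frac{N(x,u)-N(x,u^{app})}{u-u^{app}}.
\end{equation}
The coefficient $B$ is bounded, and $B=\tO(e^{-z})$. So it suffices to prove the first bound in
\eqref{linhyp}. Let $\mathcal E(t)=\sup_{z\le\ell^2}|r(t,\cdot)|$. Lemma~\ref{lem:bar}, applied to $\pm r$ with
$z_0=\log^2(T/2)$, shows that
\begin{equation}\label{out}
|r(t,x)|\le\sup_{[t/2,t]}\mathcal E+\tO\big(t^{-a-1/2}(1+z_+)\big).
\end{equation}
It remains to show that $\mathcal E=\tO(t^{-a-1/2})$.

Take a point $(t_0,x_0)\in\Omega$ with $t_0$ large and $z\le\ell_0^2$, where $\ell_0=\log t_0$. Let
$y_0$ be its moving coordinates, $m_0$ the value of $m$ there, and $\rho=\ell_0^5$. The flat coordinate
$s^0=z-\log m_0$ is at most $C\ell_0^4$ at this point. Consider the box
\[
\mathcal Q=\{t_0-\rho^4\le t\le t_0,\ |y-y_0|\le\rho^4,\ s^0\le\rho\}.
\]
In $\mathcal Q$, by \eqref{geom}, the quantities $s-s^0$, $\bs-s^0$ and $\bp-p$ tend to $0$ uniformly as
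$t_0\to+\infty$. From now on, functions on $\cC$ are evaluated at $(s^0,x)$. By Theorem~\ref{th1},
\eqref{ahead} and \eqref{taylor}, both $u$ and $u^{app}$ are $\Phi+o(1)$ and $O(e^{-s^0/2})$ in $\mathcal Q$.
Hence
\[
|B-N_u(x,\Phi)|\le o(1)\min(1,e^{-s^0/4}).
\]

Take $h_1$ from Lemma~\ref{lem:inner}(iv), with $\delta<1/4$. Let $h_2=h_1-c\rho^{-1}H\,(s^2)^\sharp$, where
$c>0$ is so small that $h_2\asymp h_1$ in $\mathcal Q$. For large $t_0$,
\[
(P+B)h_2\ge\tfrac12\omega_\delta+2cD\rho^{-1}H\ge c'\rho^{-2}h_2,\qquad|\nabla h_2|\le Ch_2.
\]
Therefore the function
\[
h_3=h_2\exp\Big(\rho^{-3}\big(t_0-t+\sqrt{1+|y-y_0|^2}\,\big)\Big)
\]
satisfies $(P+B)h_3\ge\frac12c'\rho^{-2}h_3$. On the side $s^0=\rho$ we have $h_3\ge\rho/C$. On the rest of the
parabolic boundary, $r=\tO(\min(1,e^z))=\tO(e^{-\rho}h_3)$. Finally, $h_3(t_0,x_0)\le C\ell_0^4$. Comparing
$\pm r$ with a multiple of $h_3$ and using \eqref{req}, we get
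\[
\mathcal E(t_0)\le\frac{C}{\ell_0}\sup\big\{|r|:\ t_0/2\le t\le t_0,\ z\le\rho\big\}+O(t_0^{-a-1}).
\]
With \eqref{out}, this gives $\mathcal E(t)\le C\ell^{-1}\sup_{[t/4,t]}\mathcal E+\tO(t^{-a-1/2})$. Since
$C/\ell\to0$, the first term can be absorbed, and $\mathcal E=\tO(t^{-a-1/2})$. \qed

\section{Proof of Theorem~\ref{th2}}\label{sec:coef}

The function $s_\infty$ is smooth by Theorem~\ref{th3} and the implicit function theorem. The main task is
to find $\Phi_1$, and the part of $\Phi_2$ that depends on $\ell$.

\subsubsection*{The form of the first two corrections}

The derivatives of $u$ are bounded, and those of the terms of \eqref{full} are $\tO(1)$. By
interpolation, \eqref{full} may be differentiated term by term. Insert it into \eqref{kpp}. The
coefficient of each $t^{-j/2}\ell^k$ must vanish, since $(\bs,x,\bp)$ accumulates at every point of
$\cC\times\Sigma$ as $t\to+\infty$. We have $\nabla\bs=\bp$ and $\bs_t=-\gamma(\bp)+\kappa/t$. The first
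derivatives of $\bp$ are $t^{-1}$ times smooth functions of $(\bp,S/t)$, and the second ones are
$O(t^{-2})$. So, at $\sigma=0$,
\[
\cA\Psi_1=0,\qquad\cA\Psi_2=\tfrac12e^{-s}\psi f_{uu}(x,\Phi)\Psi_1^2+\text{a function independent of }\ell.
\]
By Lemma~\ref{lem:inner}(iii), there is a polynomial $a_1$, depending on $p$, such that
\begin{equation}\label{a1}
\Phi_1=a_1(\ell)\,\Phi_s.
\end{equation}
If $a_1$ is constant in $\ell$, there is likewise a polynomial $a_2$ such that
\begin{equation}\label{a2}
\Phi_2=\Phi_{20}+a_2(\ell)\,\Phi_s,\qquad a_2(0)=0.
\end{equation}

\subsubsection*{An exact identity}

Fix $p$, and let $0<\zeta\le\zeta_0$ with $\zeta_0$ small. Set $q=(1-\zeta)p$ and
\[
\Lambda=\gamma(q)-(1-\zeta)\gamma(p)=D\zeta^2-D_3\zeta^3+O(\zeta^4).
\]
Following \cite{BBD2}, we test \eqref{kpp} against the adjoint solution
$e^{q\cdot x-\gamma(q)t}\psi_q^*=e^{(1-\zeta)z-\Lambda t}\psi_q^*$. Since $u\le C\min(1,e^{-S})$, $z\le S$ and
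$\Lambda>0$, there is no boundary term at $t=+\infty$, and
\begin{equation}\label{magic}
\int_0^\infty\!\!\int_{\R^n}N(x,u)\,e^{(1-\zeta)z-\Lambda t}\psi_q^*\,dx\,dt
=\int_{\R^n}u_0\,e^{q\cdot x}\psi_q^*\,dx.
\end{equation}
The right side is smooth up to $\zeta=0$. We compute the left side modulo $C^4([0,\zeta_0])$.

The integrand is $O(e^{-|S|/2})$, and each derivative in $\zeta$ costs a factor $C(1+t+|S|)$. So bounded
times may be discarded, and so may the region $|S|\ge K\ell$ if $K$ is large. We may therefore insert
smooth cutoffs in $t$ and in $S/t$, and replace $N(x,u)$ by a sufficiently long truncation of the expansion
$\sum t^{-j/2}\ell^kN_{jk}(\bs,x,\bp)$ deduced from \eqref{full}. Up to the cutoffs, a typical term is
\[
e^{-\Lambda t}\,t^{-\kappa(1-\zeta)-j/2}\,\ell^k\,e^{-(1-\zeta)(S-z)}\,\Pi(\bs,x,\bp),\qquad
\Pi=e^{(1-\zeta)s}N_{jk}\,\psi_q^*.
\]
By \eqref{tame}, $\Pi$ and its derivatives decay exponentially in $|s|$.

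Next, $\Pi$ may be replaced by its mean $\bar\Pi$ over $x\in\T^n$. To see this, use $(\bs,x)$ as variables of
integration. Write $\Pi-\bar\Pi$ as the divergence, in the periodic variable, of a field of mean zero, and
integrate by parts. By \eqref{geom}, a derivative in $x$ of $\bp$ or of any nonperiodic factor gains
$t^{-1/2}$, uniformly in $\zeta$. Repeating this, we see that $\Pi-\bar\Pi$ contributes a $C^4$ function.

Now fix $t$ and $\bs$, and integrate over the level set of $S$, with the surface measure divided by
$|\nabla S|=|\bp|$. On this set, $(S-z)/|p|$ is the distance to the tangent hyperplane at the point where
$\bp=p$. The product of the radii of curvature at that point is $t^{n-1}\mathcal K(S/t,p)$. Laplace's method
gives
\[
C(\zeta)\,t^{(n-1)/2}\,\mathcal K(S/t,p)^{1/2}\big(\bar\Pi(\bs,p)+\cdots\big),
\]
where $C(\zeta)>0$ is smooth, and the dots stand for an expansion in positive integer powers of $1/t$ with
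coefficients smooth in $(\zeta,\bs,S/t)$.

Finally, expand in $S/t=(\bs-\kappa\ell)/t$, integrate in $\bs$, and divide by the leading coefficient, which
is smooth and positive. We conclude that
\begin{equation}\label{C4}
\int_1^\infty e^{-\Lambda t}\,t^{-3/2+\kappa\zeta}\Big(1+\sum_{j=1}^Mt^{-j/2}d_j(\zeta,\ell)\Big)dt
\ \in\ C^4([0,\zeta_0]),
\end{equation}
where the $d_j$ are polynomials in $\ell$ with coefficients smooth in $\zeta$. We have
$N_u(x,\Phi)\Phi_s=\partial_s[N(x,\Phi)]$. So \eqref{a1}, \eqref{a2} and an integration by parts in $s$ give
\begin{equation}\label{dj}
d_1=-(1-\zeta)a_1(\ell),\qquad
d_2=d_2(\zeta,0)-(1-\zeta)a_2(\ell)-\frac\kappa2\,\frac{\partial_\tau\mathcal K(0,p)}{\mathcal K(0,p)}\,\ell,
\end{equation}
the second formula being valid once $a_1$ is known to be constant.

\subsubsection*{Cancellation of the singularities}

We use the formula, valid for noninteger $\beta$,
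\begin{equation}\label{Gamma}
\int_1^\infty e^{-\Lambda t}t^{-1-\beta}dt=\Gamma(-\beta)\Lambda^\beta+\sum_{i\ge0}\frac{(-\Lambda)^i}{i!\,(\beta-i)},
\end{equation}
and its derivatives in $\beta$. Modulo smooth functions of $\zeta\ge0$, a monomial $t^{-j/2}\ell^k$ in the
parenthesis of \eqref{C4} contributes, as $\zeta\to0$,
\[
\begin{array}{ll}
O(\zeta^2|\log\zeta|)&\text{if }j=k=0,\\[2pt]
-(1+o(1))\,\Lambda|\log\Lambda|^{k+1}/(k+1)\qquad&\text{if }j=1,\\[2pt]
(1+o(1))\,\frac43\sqrt\pi\,\Lambda^{3/2}|\log\Lambda|^k&\text{if }j=2,\\[2pt]
O(\zeta^{7/2})&\text{if }j\ge3.
\end{array}
\]
The first and third lines come from \eqref{Gamma}. For the second, replace $e^{-\Lambda t}$ by
$e^{-\Lambda t}-1$ and split the integral at $t=1/\Lambda$. For the last, use
$e^{-\Lambda t}=1-\Lambda t+O((\Lambda t)^{7/4})$.

A $C^4$ function cannot be asymptotic to a nonzero multiple of $\zeta^i|\log\zeta|^k$ with $i\le3$ and
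$k\ge1$. It follows first that $a_1$ is constant. By \eqref{Gamma}, the terms $j=0$ and $j=1$ then add up,
modulo smooth functions, to $(\Lambda^{-\kappa\zeta}-1)\Theta(\zeta)$, where
\[
\Theta(\zeta)=\Gamma(-\tfrac12+\kappa\zeta)\Lambda^{1/2}-(1-\zeta)\,a_1\,\Gamma(-1+\kappa\zeta)\Lambda
=\Theta_1\zeta+\Theta_2\zeta^2+O(\zeta^3)
\]
is smooth on $[0,\zeta_0]$. With $\gamma_E$ denoting Euler's constant,
\[
\Gamma(-\tfrac12+x)=-2\sqrt\pi\big(1+(2-2\log2-\gamma_E)x+O(x^2)\big),\qquad
\Gamma(-1+x)=-\frac1x-(1-\gamma_E)+O(x).
\]
Since $\Lambda^{-\kappa\zeta}-1\sim\kappa\zeta|\log\Lambda|$, we must have
$\Theta_1=-2\sqrt{\pi D}+a_1D/\kappa=0$. Hence
\[
a_1=2\kappa\sqrt{\pi/D},\qquad\Theta_2=-2\sqrt{\pi D}\,\Big(1+\kappa(1-2\log2)+\frac{D_3}{2D}\Big).
\]
The remaining singularity $\kappa\Theta_2\zeta^3|\log\Lambda|$ has to cancel against the term $j=2$. So $a_2$
has degree at most one, and
\[
\kappa\Theta_2+\tfrac43\sqrt\pi\,D^{3/2}\,\partial_\ell d_2(0,\ell)=0.
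\]
In view of \eqref{dj}, this says that $a_2(\ell)=-\mu(p)\ell$, with $\mu$ given by \eqref{mu}.

\subsubsection*{End of the proof}

By Theorem~\ref{th3} and Taylor's formula, in the region $|S|\le K\ell$,
\begin{equation}\label{last}
u-\phi_\bp\big(S+X(t,\bp),x\big)=\frac1t\Big(\Phi_{20}-\frac{a_1^2}{2}\Phi_{ss}\Big)(\bs,x,\bp)+o\Big(\frac1t\Big),
\end{equation}
and the function in parentheses is bounded. For $S\ge K\ell$, both terms on the left are $O(1/t)$ if $K$ is
large, by \eqref{apriori} and \eqref{Phi}.

Let $S(t_0,x_0)\le-K\log t_0$, with $K$ and $t_0$ large. Put $R=cK\log t_0$, where $c>0$ is small and
independent of $K$. By Theorem~\ref{th1}, $u$ is close to $1$ in the cylinder
$\{t_0-R\le t\le t_0,\ |x-x_0|\le R\}$. Thus $(\partial_t-L+c')(1-u)\le0$ there, with $c'>0$. Comparison with
$\exp\big(\delta(t_0-t+\sqrt{1+|x-x_0|^2}-R)\big)$, for a small fixed $\delta$, gives
$1-u(t_0,x_0)\le Ct_0^{-c\delta K}$. The same argument applies to the front. Taking $K$ large, we obtain
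\eqref{rate}.

Suppose finally that some $\widetilde X(t,p)$ gives an error $o(1/t)$. Fix $p$, and consider the points
where $\bp=p$ and $\bs$ has a prescribed value $s$. Taking $s=0$ shows that $\widetilde X-X=c(t)/t$ with
$c(t)$ bounded. By \eqref{last}, the quantity $\Phi_{20}-\frac12a_1^2\Phi_{ss}-c(t)\Phi_s$ then tends to $0$ at
these points, for every $s$. Its last two terms are $O(se^{-s})$ as $s\to+\infty$. But the only term cubic in
$s$ in $\Psi_2$ comes from the first term of \eqref{V0}, so that
\[
\Phi_{20}=-\frac{Z}{4D}\,\psi\,e^{-s}\big(s^3+O(s^2)\big).
\]
This is a contradiction for large $s$. \qed

\end{document}
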